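\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\wh}{\widehat}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}
\title{Random digit sets and Cantor maximal operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every $s\in(0,1)$ there is a probability measure on a
Cantor set of dimension $s$ whose maximal operator over all dilations is
bounded on $L^p(\R)$ for every $p\ge 1+1/s$. The condition $p\ge 1/s$ is
necessary, and $L^p$ bounds of this kind were previously known only for
$s>1/2$. We also obtain a measure on a set of box dimension zero which
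differentiates $L^\infty$, and a version of Marstrand's projection theorem,
with the optimal integrability exponent, for a Cantor set of directions of
any positive dimension. The digits of our Cantor sets are chosen by a union
bound over small covers, built by the Fourier sampling method of Alon and
Pham.
\end{abstract}

\section{Introduction}

Given a compactly supported probability measure $\mu$ on $(0,\infty)$,
define the averages and the maximal operator
\[
  T_tf(x)=\int f(x+ty)\,d\mu(y),\qquad \MM f(x)=\sup_{t>0}|T_tf(x)|.
\]
We say that $\mu$ \emph{differentiates} $L^p$ if for every Borel function
$f\in L^p(\R)$ we have $T_tf(x)\to f(x)$ as $t\to0$ for almost every $x$.
When $\mu$ is uniform on an interval, the behavior of these averages is
described by the theorems of Hardy--Littlewood and Lebesgue. In dimension
two and above, the theorems of Stein \cite{St} and Bourgain \cite{B86} on
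spherical means show that singular measures can also have bounded maximal
operators, thanks to curvature. On the line there is no curvature, and a
basic question is how thin the support of such a measure can be.

In this paper we answer this question by a method developed for random
Cayley graphs. We begin with the two problems to which we apply it.
\vspace{5pt}

{\noindent\bf Cantor maximal operators.}
Suppose that the support of $\mu$ has Hausdorff dimension $s$. For each
$s'>s$ there are a point $y_0$ and arbitrarily small $\delta$ with
$\mu([y_0-\delta,y_0+\delta])\ge\delta^{s'}$. The function
$f=1_{[-2\delta,2\delta]}$ then satisfies $\MM f\ge\delta^{s'}$ on
$[-2y_0,-y_0]$. Hence $\MM$ can be bounded on $L^p$ only if $p\ge1/s$, and
when $s=0$ it is unbounded for every finite $p$.

The first examples of dimension less than one are due to \L aba and
Pramanik, whose work also answered a question of Aversa and Preiss on
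differentiation.

\begin{thm}[\cite{LP}]
For every $s\in(2/3,1]$ there is a singular measure, supported on a set of
dimension $s$, for which $\MM$ is bounded on $L^p(\R)$ whenever
$p>(2-s)/s$.
\end{thm}

Shmerkin and Suomala improved the range of $p$, reaching the optimal one up
to the endpoint in some cases, and lowered the dimension to $1/2$.

\begin{thm}[\cite{SS}]
For every $s\in(1/2,1)$ there is an Ahlfors regular measure of dimension $s$
for which $\MM$ is bounded on $L^2(\R)$.
\end{thm}

Both proofs estimate the intersections of affine copies of a random Cantor
set. Dimension $1/2$ is a natural limit for this approach, since below it
two typical copies are disjoint. \L aba \cite{L} used decoupling for
$\Lambda(p)$ sets to treat small dimensions, at the cost of derivatives. For
$p\ge2$, $s>2/p$ and $\delta>0$ she constructed a Cantor measure of
dimension less than $s$ whose maximal operator maps the Sobolev space
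$L^p_\delta$ to $L^p$. To our knowledge, it has remained open whether any
measure supported on a set of dimension at most $1/2$ has a maximal operator
bounded on $L^p$ for some finite $p$. We show that every positive dimension
is possible, and that for bounded functions dimension zero suffices.

\begin{thm}\label{thm:main}
For every $s\in[0,1)$ there is a probability measure $\mu$ on $[1,2]$, whose
support has Hausdorff and box dimension $s$, with the following properties.
\begin{enumerate}
\item[(i)] If $s>0$ and $1+1/s\le p<\infty$, then $\MM$ is bounded on
$L^p(\R)$ and $\mu$ differentiates $L^p$.
\item[(ii)] For every $\epsilon>0$ there is $C_\epsilon$ such that
$|\{\MM f>\epsilon\}|\le C_\epsilon\|f\|_1$ for all Borel $f$ with
$|f|\le1$. Moreover, $\mu$ differentiates $L^\infty$.
\end{enumerate}
\end{thm}

For example, there is a compact set $K\subseteq[1,2]$ of box dimension zero
such that any Borel set containing a copy $x+t(x)K$, $t(x)>0$, for each
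$x\in[0,1]$ has positive Lebesgue measure.

The exponent in (i) exceeds the necessary one by $1$, so the two are
asymptotically equal as $s\to0$. We do not close this gap, and for $s>1/2$
the range in \cite{SS} is better than ours.
\vspace{5pt}

{\noindent\bf Projections in a thin set of directions.}
For $a\in\R$ let $\pi_a(x,t)=x+at$. Let $\nu$ be a compactly supported
finite measure on $\R^2$ which is \emph{$\alpha$-Frostman}, that is,
$\nu(B(z,r))=O(r^\alpha)$ uniformly in $z$ and $r$. If $\alpha>1$ then, by
Marstrand's theorem \cite{M}, the projection $\pi_a\nu$ is absolutely
continuous for Lebesgue-almost every $a$. Falconer's estimate \cite{F} allows
Lebesgue measure to be replaced by any Frostman measure of dimension greater
than $2-\alpha$. For a suitable Cantor measure, no relation between the two
dimensions is needed.

\begin{thm}\label{thm:proj}
For every $s\in(0,1)$ there is a probability measure $\rho$ on $[0,1]$, whose
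support has Hausdorff and box dimension $s$, such that the following holds.
If $\nu$ is $\alpha$-Frostman for some $\alpha>1$, then $\pi_a\nu$ is
absolutely continuous for $\rho$-almost every $a$, and
\[
   \int\|\pi_a\nu\|_{1+s}^{1+s}\,d\rho(a)<\infty .
\]
\end{thm}

The exponent $1+s$ cannot be increased for any $\rho$ of dimension $s$ (see
Remark \ref{rmk:sharp}).
\vspace{5pt}

{\noindent\bf The key result.}
In their work on sparse random Cayley graphs, Alon and Pham \cite{AP}
approximate a convolution at every point by an average of a few characters
sampled from its Fourier expansion. The level sets of these averages form a
small family, a \emph{cover}, and a union bound over the cover controls all
convolutions at once. We apply this idea to the Fourier transforms that
appear at a single scale of a Cantor construction.

\begin{thm}\label{thm:digits}
There is an absolute constant $C$ such that for all integers $b\ge4$ and
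$1\le k\le b$ there is a set $A\subseteq\{0,\dots,b-1\}$ of size $k$
satisfying, for every $F\in L^1(\R)$,
\[
  \frac1k\sum_{d\in A}|\wh F(d)|^2\le
  \frac Cb\sum_{d=0}^{b-1}|\wh F(d)|^2+\frac{C(\log b)^3}{k}\|F\|_1^2 .
\]
\end{thm}

Estimates of this kind are familiar from the study of restricted isometries
\cite{RV}, where the sampling step is known as Maurey's empirical method. Our
contribution lies in the way the estimate is iterated. The usual route to a
maximal inequality is an $L^p(dx\,dt)$ bound for $T_tf(x)$ that gains $1/p$
derivatives. This requires $p\ge2/s$, as one sees by testing on a single
frequency. We work instead with positive measures on the dual side. At each
scale we follow an oscillating function $g$ together with a positive majorant
$G$, and we use Theorem \ref{thm:digits} to show that
\[
   \int|g|^2G^{s-1}
\]
decreases by a factor of about $k$, where $k\approx b^s$. The weight
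$G^{s-1}$ balances the two terms of the theorem exactly.

Two further ideas are borrowed. The restriction to narrow frequency bands,
followed by an iteration over the scales of the Cantor set, comes from \L aba
\cite{L}, who adapted an argument of Pramanik and Seeger \cite{PS}. To remove
a small loss we convolve with a thin measure having Fourier decay, in the
spirit of Shmerkin's work on Bernoulli convolutions \cite{Sh}. This last step
is not tied to our method, and we expect that it also applies to the
estimates of \cite{L} in their range $p>2/s$.
\vspace{5pt}

{\noindent\bf Paper organization.}
Section \ref{sec:cover} contains the covering lemma and the proof of Theorem
\ref{thm:digits}. In Section \ref{sec:iter} we construct the Cantor measure
and carry out the iteration. Theorems \ref{thm:proj} and \ref{thm:main} are
deduced in Section \ref{sec:app}, and Section \ref{sec:end} lists some
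remaining questions.

\section{The covering lemma}\label{sec:cover}

\subsection{Preliminaries on Fourier analysis}

We write $e(u)=\exp(2\pi\sqrt{-1}\,u)$ and
$\wh F(\xi)=\int F(u)e(-u\xi)\,du$. The notation $U\lesssim V$ means
$U\le CV$. Unless stated otherwise, $C,c>0$ and all implied constants are
absolute. In particular they do not depend on the exponents $p$ and $q$. For a
finite measure $\nu$ on $\R^2$ we have $\wh{\pi_a\nu}(\xi)=\wh\nu(\xi,a\xi)$,
and a function $g\in L^1(\R^2)$ projects to $\pi_ag(y)=\int g(y-at,t)\,dt$.

Fix a smooth even function $\beta:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and
supported in $[-2,2]$. Put $\gamma(\xi)=\beta(\xi)-\beta(2\xi)$, which is
supported in $1/2\le|\xi|\le2$. For $i\in\Z$ let $S_i$ and $P_i=S_i-S_{i-1}$
be the operators on $\R$ with multipliers $\beta(\xi/2^i)$ and
$\gamma(\xi/2^i)$. Let $\Delta_i$ be the operator on $\R^2$ with multiplier
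$\gamma(\xi/2^i)\beta(\eta/2^{i+4})$. The kernels of these operators are real,
even, and have bounded $L^1$ norms. Interpolation between $p=2$ and
$p=\infty$ gives
\begin{equation}\label{eq:LP}
  \Big(\sum_{i\in\Z}\|P_if\|_p^p\Big)^{1/p}\lesssim\|f\|_p\qquad(p\ge2).
\end{equation}
Finally, we fix two even Schwartz functions on $\R$. The first, $\phi$, has
$\wh\phi=1$ on $[-3,3]$. The second, $\chi$, is nonnegative, is at least $1$
on $[-2,2]$, and has $\wh\chi$ supported in $[-1,1]$.

\subsection{Covers and digit sets}

Put $D=\{0,\dots,b-1\}$. The next lemma is the sampling argument of
\cite{AP}, with a continuous set of frequencies.

\begin{lem}\label{lem:cover}
Let $b\ge4$ and $0\le\ell\le\log_2b$ be integers, and let $\eta=2^{-\ell}$.
There is a collection $\FF_\ell$ of subsets of $D$ with
\[
   |\FF_\ell|\le\exp\big(C4^\ell(\log b)^2\big)
\]
such that for every $F$ with $\|F\|_1=1$ there is $Z\in\FF_\ell$ satisfying
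\[
  \{d\in D:|\wh F(d)|\ge\eta\}\subseteq Z\subseteq
  \{d\in D:|\wh F(d)|\ge\eta/2\}.
\]
\end{lem}

\begin{proof}
Let $m=\lceil768\eta^{-2}\log b\rceil$. Sample $u_1,\dots,u_m$ independently
with density $|F|$, and put $\zeta_j=F(u_j)/|F(u_j)|$. The random function
\[
   \Psi(d)=\frac1m\sum_{j=1}^m\zeta_je(-u_jd)
\]
has expectation $\wh F(d)$. Hoeffding's inequality for the real and imaginary
parts shows that $|\Psi(d)-\wh F(d)|>\eta/8$ with probability at most
$4\exp(-m\eta^2/256)\le4b^{-3}$. So some choice of the samples gives an error
of at most $\eta/8$ for all $d\in D$.

Reduce each $u_j$ modulo $1$ and round it to a multiple of $1/(200b^2)$.
Round the real and imaginary parts of each $\zeta_j$ toward zero to multiples
of $1/(100b)$. This changes $\Psi$ by at most $1/(8b)\le\eta/8$ on $D$. There
are at most $(Cb^4)^m$ possible rounded functions $\Psi'$. Take $\FF_\ell$ to
consist of the sets $\{d\in D:|\Psi'(d)|\ge3\eta/4\}$.
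\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:digits}]
Let $A$ be a uniformly random $k$-subset of $D$. For $Z\subseteq D$ and an
integer $j\ge6k|Z|/b$, the probability that $|A\cap Z|\ge j$ is at most
$\binom kj(|Z|/b)^j\le2^{-j}$. By a union bound, if $C'$ is a large enough
constant then some $A$ satisfies
\[
   |A\cap Z|\le6k|Z|/b+C'4^\ell(\log b)^2
\]
for all $\ell\le\log_2b$ and all $Z\in\FF_\ell$.

Let $\|F\|_1=1$, so that $|\wh F|\le1$, and let $Z_\ell$ be the sets given by
Lemma \ref{lem:cover}. The elements of $A$ with $|\wh F(d)|<2/b$ contribute
at most $1$ to $\sum_{d\in A}|\wh F(d)|^2$. Every other element satisfies
$2^{-\ell}\le|\wh F(d)|<2^{1-\ell}$ for some $\ell\le\log_2b$, and then lies
in $Z_\ell$. Therefore
\[
  \sum_{d\in A}|\wh F(d)|^2\le1+\sum_\ell4^{1-\ell}|A\cap Z_\ell|
  \lesssim(\log b)^3+\frac kb\sum_\ell4^{-\ell}|Z_\ell|.
\]
Since $|\wh F|\ge2^{-\ell-1}$ on $Z_\ell$, the last sum is
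$\lesssim\sum_{d\in D}|\wh F(d)|^2$.
\end{proof}

\section{From digit sets to projections}\label{sec:iter}

\subsection{One scale}

For $z=(X,U)\in\R^2$ write $\br z=1+|X|+|U|$. Let $W(z)=c_0\br z^{-4}$, with
$c_0$ chosen so that $\int W=1$.

\begin{lem}\label{lem:step}
Let $0<\sigma\le1$, and let $A$ be as in Theorem \ref{thm:digits} with
$k\ge b^\sigma$. Let $\kappa\in\R$ and $\theta_d\in[0,1]$ for $d\in A$, and
put
\[
   K_d(X,U)=e(\kappa X+dU)\,\phi(X+\theta_dU)\,\phi(U).
\]
Let $g$ and $G$ be bounded measurable functions on $\R^2$. Assume that $G>0$
and that
\begin{equation}\label{eq:slow}
  G(z')\le256\,G(z)\quad\text{whenever }z-z'\in[-1,1]\times[-1/b,1/b].
\end{equation}
Then
\[
  \frac1k\sum_{d\in A}\int|g*K_d|^2(G*W)^{\sigma-1}
  \lesssim\frac{(\log b)^3}{b^\sigma}\int|g|^2G^{\sigma-1}.
\]
\end{lem}

\begin{proof}
Put $\bar G=G*W(0)$ and $J=\int|g|^2G^{\sigma-1}W$. We show that
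\begin{equation}\label{eq:point}
  \frac1k\sum_{d\in A}|g*K_d(0)|^2\lesssim
  \frac{(\log b)^3}{b^\sigma}\,J\,\bar G^{1-\sigma}.
\end{equation}
The hypotheses are translation invariant, so the same bound then holds at
every point. Multiplying it by $(G*W)^{\sigma-1}$ and integrating proves the
lemma.

As $\phi$ is even and
$\phi(X+\theta_dU)=\phi(X)+\int_0^{\theta_d}U\phi'(X+\theta U)\,d\theta$, we
have
\begin{equation}\label{eq:ftc}
  |g*K_d(0)|\le|\wh{F_*}(d)|+\int_0^1|\wh{F_\theta}(d)|\,d\theta,
\end{equation}
where
\begin{align*}
  F_*(U)&=\phi(U)\int g(X,U)e(-\kappa X)\phi(X)\,dX,\\
  F_\theta(U)&=U\phi(U)\int g(X,U)e(-\kappa X)\phi'(X+\theta U)\,dX.
\end{align*}
These functions do not depend on $d$. Let $F$ be any one of them. Since
$\br z\le2(1+|X+\theta U|)(1+|U|)$ for $0\le\theta\le1$, we have
\[
   |F(U)|\lesssim\int|g(z)|\br z^{-10}\,dX.
\]
We now bound the two terms in Theorem \ref{thm:digits}. By the
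Cauchy--Schwarz and Jensen inequalities,
\[
  \|F\|_1^2\lesssim\Big(\int|g|W\Big)^2\le J\int G^{1-\sigma}W
  \le J\,\bar G^{1-\sigma}.
\]
By Parseval's identity and Cauchy--Schwarz,
\[
  \sum_{d\in\Z}|\wh F(d)|^2=\int_0^1\Big|\sum_{j\in\Z}F(U+j)\Big|^2dU
  \lesssim\int|F(U)|^2(1+|U|)^2dU\lesssim\int|g|^2\br z^{-8}.
\]
Integrating $GW$ over the box $z+[-1,1]\times[-1/b,1/b]$ and using
\eqref{eq:slow} gives $G(z)\lesssim b\br z^4\bar G$. Hence
\[
  |g|^2\br z^{-8}\lesssim(b\bar G)^{1-\sigma}|g|^2G^{\sigma-1}\br z^{-4},
\]
and so $\sum_d|\wh F(d)|^2\lesssim b^{1-\sigma}J\bar G^{1-\sigma}$. Theorem
\ref{thm:digits} now yields
\[
  \frac1k\sum_{d\in A}|\wh F(d)|^2\lesssim
  \Big(b^{-\sigma}+\frac{(\log b)^3}k\Big)J\,\bar G^{1-\sigma}.
\]
Together with \eqref{eq:ftc} and Minkowski's inequality, this proves
\eqref{eq:point}.
\end{proof}

\subsection{All scales}

Fix $s\in[0,1)$. Put $r_0=1$, and for $m\ge1$ put
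\[
  b_m=4^m,\qquad r_m=\frac1{b_1\cdots b_m}=2^{-m(m+1)},\qquad
  k_m=\Big\lceil b_m^{\max(s,\,m^{-1/4})}\Big\rceil.
\]
Let $A_m$ be a set given by Theorem \ref{thm:digits} for $b_m$ and $k_m$.
Choose $d_m\in A_m$ uniformly and independently, and let $\rho$ be the law of
\[
   a=\sum_{m\ge1}d_mr_m\in[0,1].
\]
We write $a_m=\sum_{j\le m}d_jr_j$, so that $a_0=0$ and $0\le a-a_m\le r_m$.

We have $k_1\cdots k_n=r_n^{-s+o(1)}$ and $r_{n+1}=r_n^{1+o(1)}$. It follows
that the support of $\rho$ has upper box dimension at most $s$, and that
\begin{equation}\label{eq:frost}
   \rho(I)\le|I|^{s-o(1)}\quad\text{uniformly over intervals $I$, as }|I|\to0.
\end{equation}
Thus the support has Hausdorff and box dimension $s$.

Let $\nu$ be a nonzero finite positive measure on $\R\times[-2,2]$, and let
$\chi\nu$ denote $\chi(t)\,d\nu(x,t)$. Given $0<\sigma\le1$, put $q=1+\sigma$
and $p=1+1/\sigma$, so that $1/p+1/q=1$ and $\sigma=q/p$. Define the finite
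quantities
\begin{gather*}
  X_i=\big(\E\|S_i\pi_a(\chi\nu)\|_q^q\big)^{1/q},\qquad
  Y_i=\big(\E\|P_i\pi_a(\chi\nu)\|_q^q\big)^{1/q},\\
  E_i=2^{-i/p}\|\Delta_i\nu\|_q ,
\end{gather*}
where the expectation is over $a$ with law $\rho$. Finally, put
$\tau_i=\max(s,i^{-1/8})$.

\begin{thm}\label{thm:iter}
There is an absolute constant $C$ such that the following holds with
$\Lambda_i=\exp(C\sqrt i\log i)$. If $i\ge3$ and $0<\sigma\le\tau_i$, then
\begin{equation}\label{eq:Y}
   Y_i\le\Lambda_iE_i^{q/2}X_i^{1-q/2}
\end{equation}
and
\begin{equation}\label{eq:X}
   X_i\le2X_2+\Big(2\sum_{j=3}^i\Lambda_jE_j^{q/2}\Big)^{2/q}.
\end{equation}
\end{thm}

\begin{proof}
We first deduce \eqref{eq:X} from \eqref{eq:Y}. Let
$X^*=\max_{2\le j\le i}X_j$. The sequence $\tau_j$ is nonincreasing, so
\eqref{eq:Y} applies for all $3\le j\le i$. The triangle inequality gives
\[
  X^*\le X_2+(X^*)^{1-q/2}\sum_{j=3}^i\Lambda_jE_j^{q/2}.
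\]
One of the two terms on the right is at least $X^*/2$, and \eqref{eq:X}
follows.

To prove \eqref{eq:Y}, let $n$ be the largest integer with $2^{i-1}r_n\ge1$.
Then $1\le n\le\sqrt i$, so $k_m\ge b_m^\sigma$ for all $m\le n$. Put
\[
   B=b_{n+1}=\exp(O(\sqrt i)),\qquad L=2^{i-1}/B,
\]
and note that $r_n<2^{1-i}B$. Since $\wh\chi$ is supported in $[-1,1]$,
taking Fourier transforms shows that
\[
   P_i\pi_a(\chi\nu)=\pi_a(\chi\Delta_i\nu).
\]
Fix a smooth even real function $\psi$, supported in $(-1,1)$, with
$\sum_{j\in\Z}\psi(\xi-j)=1$. Then $\Delta_i\nu$ is the sum of at most $8B$
functions $g$ of the form
\[
  \wh g(\xi,\eta)=\psi\Big(\frac{\xi-\xi_0}L\Big)\wh{\Delta_i\nu}(\xi,\eta),
  \qquad\xi_0\in L\Z,\quad2^{i-1}\le|\xi_0|\le2^{i+1}.
\]
It suffices to bound $\pi_a(\chi g)$ for one such $g$. Replacing $\xi_0$ by
$-\xi_0$ conjugates $g$, so we may assume that $\xi_0>0$.

Put $\lambda_m=\xi_0r_m$. Our choices give
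\begin{equation}\label{eq:scales}
  1\le\lambda_n\le4B,\qquad Lr_{m-1}\le\lambda_m\quad(1\le m\le n).
\end{equation}
For $v\in\R$ define the kernels
\begin{align*}
  K_{m,v}(x,t)&=L\lambda_m\,e(\xi_0(x+vt))\,\phi(L(x+vt))\,\phi(\lambda_mt),\\
  W_{m,v}(x,t)&=L\lambda_m\,W\big(L(x+vt),\lambda_mt\big).
\end{align*}
Each $W_{m,v}$ is a probability density. Set $g_0=g$ and $G_0=\nu*W_{0,0}$,
and for $1\le m\le n$ set
\[
   g_m=g_{m-1}*K_{m,a_m},\qquad G_m=G_{m-1}*W_{m,a_{m-1}}.
\]
Thus $g_m$ depends only on $d_1,\dots,d_m$, and $G_m$ only on
$d_1,\dots,d_{m-1}$.
\vspace{0.2cm}

\noindent{\bf Claim 1:}\, $\|\pi_a(\chi g)\|_q\lesssim\|g_n\|_q$.
\vspace{0.2cm}

The Fourier transform of $\pi_a(\chi g)$ at $\xi$ involves only the values
$\wh g(\xi,\eta)$ with $|\xi-\xi_0|\le L$ and $|\eta-a\xi|\le1$. At such
points $|\eta-a_m\xi|\le1+2\xi_0r_m\le3\lambda_m$ for all $m\le n$, and
therefore
\[
  \wh{K_{m,a_m}}(\xi,\eta)=\wh\phi\Big(\frac{\xi-\xi_0}L\Big)
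  \wh\phi\Big(\frac{\eta-a_m\xi}{\lambda_m}\Big)=1.
\]
Hence $\pi_a(\chi g)=\pi_a(\chi g_n)$. By H\"older's inequality in $t$, the
$L^q$ norm of this function is at most $\|\chi\|_p\|g_n\|_q$.
\vspace{0.2cm}

\noindent{\bf Claim 2:}\,
$\displaystyle\E\int|g_n|^2G_n^{\sigma-1}\le\exp(O(\sqrt i\log i))\,E_i^q$.
\vspace{0.2cm}

Write $\Phi_m=\E\int|g_m|^2G_m^{\sigma-1}$. The function $g$ is the
convolution of $\nu$ with a kernel of modulus
\[
  \lesssim L(1+L|x|)^{-4}\,2^i(1+2^i|t|)^{-4}\lesssim W_{0,0}(x,t).
\]
As $\nu$ is positive, $|g|\lesssim G_0$. Since $\sigma\le1$, this gives
$\Phi_0\lesssim\|g\|_q^q\lesssim\|\Delta_i\nu\|_q^q$.

Now let $1\le m\le n$, condition on $d_1,\dots,d_{m-1}$, and use the
coordinates
\[
   X=L(x+a_{m-1}t),\qquad U=\lambda_mt.
\]
In these coordinates, convolution with $W_{m,a_{m-1}}$ becomes convolution
with $W$. Convolution with $K_{m,a_m}$ becomes convolution with the kernel
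$K_{d_m}$ of Lemma \ref{lem:step}, where $\kappa=\xi_0/L$ and
$\theta_d=Ld/\xi_0\in[0,1]$.

We check \eqref{eq:slow} for $G_{m-1}$. This function is the convolution of a
positive measure with $W_{m-1,v}$, where $v=a_{m-2}$ if $m\ge2$ and $v=0$ if
$m=1$. In both cases $L|a_{m-1}-v|\le\lambda_{m-1}$, by \eqref{eq:scales}. A
displacement with $|X|\le1$ and $|U|\le1/b_m$ therefore has
$\lambda_{m-1}|t|\le1$ and $L|x+vt|\le2$. It changes $W_{m-1,v}$, and hence
$G_{m-1}$, by a factor of at most $4^4$.

Lemma \ref{lem:step} now gives $\Phi_m\le Cm^3b_m^{-\sigma}\Phi_{m-1}$.
Consequently
\[
   \Phi_n\le C^{n+1}(n!)^3\,r_n^\sigma\,\|\Delta_i\nu\|_q^q .
\]
The claim follows because $r_n<2^{1-i}B$ and $\sigma=q/p$.
\vspace{0.2cm}

\noindent{\bf Claim 3:}\, $\|G_n\|_q\lesssim B\,\|S_i\pi_a(\chi\nu)\|_q$.
\vspace{0.2cm}

By Young's inequality, $\|G_n\|_q\le\|\nu*W_{n,a_{n-1}}\|_q$. Put
$w(y)=L(1+L|y|)^{-2}$. By \eqref{eq:scales} we have
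$L|a-a_{n-1}|\le\lambda_n$, and so
\[
  W_{n,a_{n-1}}(x,t)\lesssim W_{n,a}(x,t)\lesssim B\,w(x+at)(1+|t|)^{-2}.
\]
Since $\nu$ is supported in $|t|\le2$, it follows that
$\|G_n\|_q\lesssim B\|\pi_a\nu*w\|_q$. Let $\chi_i(y)=2^i\chi(2^iy)$. We have
$w\lesssim\chi_i*w$ because $2^i\ge L$. Also $\nu\le\chi\nu$ and
$\chi_i=S_i\chi_i$. Thus
\[
  0\le\pi_a\nu*w\lesssim\pi_a(\chi\nu)*\chi_i*w
  =\big(S_i\pi_a(\chi\nu)\big)*\chi_i*w,
\]
and another application of Young's inequality proves the claim.
\vspace{0.2cm}

Finally, write $|g_n|^q=(|g_n|^2G_n^{\sigma-1})^{q/2}(G_n^q)^{1-q/2}$.
H\"older's inequality and the three claims give
\[
  \E\|\pi_a(\chi g)\|_q^q\lesssim
  \Phi_n^{q/2}\big(\E\|G_n\|_q^q\big)^{1-q/2}
  \le\exp(O(\sqrt i\log i))\big(E_i^{q/2}X_i^{1-q/2}\big)^q .
\]
Taking $q$th roots and summing over the at most $8B$ choices of $\xi_0$
proves \eqref{eq:Y}.
\end{proof}

\section{Applications}\label{sec:app}

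\subsection{Projections in a thin set of directions}

\begin{proof}[Proof of Theorem \ref{thm:proj}]
Let $\rho$ be the measure constructed above, and take $\sigma=s$. Constants
in this proof may depend on $\nu$. After a dilation we may assume that $\nu$
is supported in $|t|\le2$. We have $\|\Delta_i\nu\|_1\lesssim1$, and the
Frostman condition gives $\|\Delta_i\nu\|_\infty\lesssim2^{i(2-\alpha)}$.
Hence $E_i\lesssim2^{-i(\alpha-1)/p}$, and $\sum_i\Lambda_iE_i^{q/2}$
converges. By \eqref{eq:X} the sequence $X_i$ is bounded, and then
$\sum_iY_i<\infty$ by \eqref{eq:Y}.

Therefore $\sup_{i\ge2}\|S_i\pi_a(\chi\nu)\|_q$ lies in $L^q(\rho)$. Whenever
this supremum is finite, it bounds the $L^q$ norm of a density for
$\pi_a(\chi\nu)$. The theorem follows since $\pi_a\nu\le\pi_a(\chi\nu)$.
\end{proof}

\begin{rmk}\label{rmk:sharp}
Let $\rho$ be any probability measure whose support has Hausdorff dimension
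$s$, and let $q>1+s$. Choose $s'>s$ and $\alpha\in(1,2)$ with
$q(2-\alpha)>1+s'$. There are $v$ and arbitrarily small $\delta$ with
$\rho([v-\delta,v+\delta])\ge\delta^{s'}$. Let $\nu_\delta$ have density
$\delta^{\alpha-2}$ on $\{|x+vt|\le\delta,\ |t|\le1\}$. These measures are
$\alpha$-Frostman uniformly in $\delta$. For $|a-v|\le\delta$, the projection
$\pi_a\nu_\delta$ has mass $4\delta^{\alpha-1}$ on an interval of length
$4\delta$. Thus
\[
  \int\|\pi_a\nu_\delta\|_q^q\,d\rho(a)\ge\delta^{1+s'-q(2-\alpha)}\to\infty.
\]
A sum $\sum_j2^{-j}\nu_{\delta_j}$, with $\delta_j$ decreasing fast enough,
shows that Theorem \ref{thm:proj} fails with the exponent $q$.
\end{rmk}

\subsection{Cantor maximal operators}

The measures that arise from a maximal operator are only $1$-Frostman, and
for them Theorem \ref{thm:iter} loses the factor $\Lambda_i$. The following
measure recovers this loss without changing the dimension.

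\begin{lem}\label{lem:omega}
There is a probability measure $\omega$ on $[3,5]$, whose support has box
dimension zero, such that
$|\wh\omega(\xi)|\lesssim\exp(-c(\log|\xi|)^{3/4})$ for $|\xi|\ge1$.
\end{lem}

\begin{proof}
Let $\omega_m$ be the empirical measure of $h_m=\lceil2^{\sqrt m}\rceil$
independent uniform points in $[0,r_{m-1}]$. We claim that for all large $m$
the points can be chosen so that
\begin{equation}\label{eq:omega}
  |\wh{\omega_m}(\xi)|\le2^{-\sqrt m/3}\qquad
  \text{for }r_m^{-1}\le|\xi|\le r_{3m}^{-1}.
\end{equation}
Indeed, in this range the expectation of $\wh{\omega_m}(\xi)$ has modulus at
most $4^{-m}$. By Hoeffding's inequality, a deviation of $2^{-\sqrt m/3}/2$
has probability at most $4\exp(-c2^{\sqrt m/3})$. Since $\wh{\omega_m}$ is
$2\pi$-Lipschitz, it suffices to take a union bound over a $4^{-m}$-net,
which has $2^{O(m^2)}$ points.

Let $\omega$ be the infinite convolution $\omega_1*\omega_2*\cdots$,
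translated by $3$. Its support is covered by $h_1\cdots h_n=2^{O(n^{3/2})}$
intervals of length $2r_n$, so it has box dimension zero. If $n$ is large and
$r_n^{-1}\le|\xi|\le r_{n+1}^{-1}$, then \eqref{eq:omega} applies for all
$n/2\le m\le n$. This gives $|\wh\omega(\xi)|\le\exp(-cn^{3/2})$, while
$\log|\xi|$ has order $n^2$.
\end{proof}

From now on, let $\mu=\rho*\omega$. Its support lies in $[3,6]$ and has upper
box dimension at most $s$. The bound \eqref{eq:frost} passes to $\mu$, so the
Hausdorff and box dimensions are both $s$. Dilating $\mu$ does not change
$\MM$, and a dilation by $1/3$ moves the support into $[1,2]$. It is
therefore enough to prove (i) and (ii) for $\mu$.

\begin{lem}\label{lem:freq}
If $i\ge3$ and $1+1/\tau_i\le p<\infty$, then every real $f\in L^p(\R)$
satisfies
\[
  \Big\|\sup_{1\le t\le2}|T_tP_if|\Big\|_p\le
  \exp\big(C\sqrt i\log i-c\,i^{3/4}/p\big)\|f\|_p .
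\]
\end{lem}

\begin{proof}
Put $\sigma=1/(p-1)\le\tau_i$ and $q=1+\sigma$. The function $T_tP_if(x)$ is
continuous in $(x,t)$, so the supremum is attained up to a factor $2$ at a
measurable choice $t(x)\in[1,2]$. By duality it suffices to bound
\[
   I=\int h(x)\,T_{t(x)}P_if(x)\,dx,
\]
where $h\ge0$ is bounded, has compact support, and satisfies $\|h\|_q=1$.
Define a positive measure $\nu$ on $\R\times[1,2]$ by
\[
  \int H\,d\nu=\iint H\big(x+t(x)y,\,t(x)\big)\,\frac{h(x)}{\chi(t(x))}
  \,d\omega(y)\,dx .
\]
Then $I=\E\int f\cdot P_i\pi_a(\chi\nu)$, and so $|I|\le\|f\|_pY_i$. The
measure $\pi_a(\chi\nu)$ is obtained from $h(x)\,dx$ by moving mass a
distance of at most $12$. Hence $|S_2\pi_a(\chi\nu)|$ is at most a constant
times the convolution of $h$ with $(1+|x|)^{-2}$, and $X_2\lesssim1$.

We next estimate $E_j$ for $j\ge3$. For a Schwartz function $H$ on $\R^2$,
put
\[
   F(x,t)=\int(\Delta_jH)(x+ty,t)\,d\omega(y),\qquad(x,t)\in\R\times[1,2].
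\]
By H\"older's inequality,
\[
  \Big|\int H\cdot\Delta_j\nu\Big|=\Big|\int\Delta_jH\,d\nu\Big|
  \le\Big\|\sup_{1\le t\le2}|F(\cdot,t)|\Big\|_p .
\]
Plancherel's theorem in $x$ and Lemma \ref{lem:omega} give
$\|F\|_2\lesssim\exp(-cj^{3/4})\|H\|_2$, and trivially
$\|F\|_\infty\lesssim\|H\|_\infty$. By interpolation,
\[
   \|F\|_p\lesssim\exp(-2cj^{3/4}/p)\|H\|_p .
\]
Moreover $\|\partial_tF\|_p\lesssim\|\nabla\Delta_jH\|_p\lesssim2^j\|H\|_p$.
The inequality
$\sup_t|F|^p\le\int_1^2(|F|^p+p|F|^{p-1}|\partial_tF|)\,dt$ now gives
\[
  \Big\|\sup_{1\le t\le2}|F(\cdot,t)|\Big\|_p\lesssim
  \|F\|_p+\|F\|_p^{1/q}\|\partial_tF\|_p^{1/p}
  \lesssim2^{j/p}\exp(-cj^{3/4}/p)\|H\|_p,
\]
where we used $q\le2$. Thus $E_j\lesssim\exp(-cj^{3/4}/p)$.

In particular $E_j\lesssim1$, so \eqref{eq:X} yields
$X_i\le\exp(O(\sqrt i\log i))$. Substituting this and the bound on $E_i$ into
\eqref{eq:Y} completes the proof.
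\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
First let $f$ be real, continuous and compactly supported. For $i\ge3$ define
\[
  \MM_if=\sup_{j\in\Z}\ \sup_{2^{-j}\le t\le2^{1-j}}|T_tP_{i+j}f|.
\]
For each $J\ge2$ and $j\in\Z$ we have $f=S_{J+j}f+\sum_{i>J}P_{i+j}f$, with
uniform convergence. If $t\le2^{1-j}$, then $|T_tS_{J+j}f|\le C_Jf^*$, where
$f^*$ is the Hardy--Littlewood maximal function. Hence
\begin{equation}\label{eq:split}
   \MM f\le C_Jf^*+\sum_{i>J}\MM_if .
\end{equation}
Note that $P_{i+j}f=P_{i+j}(P_{i+j-1}+P_{i+j}+P_{i+j+1})f$. We bound the
supremum over $j$ by the $\ell^p$ norm, apply a rescaled Lemma \ref{lem:freq}
to each term, and use \eqref{eq:LP}. This gives
\begin{equation}\label{eq:Mi}
  \|\MM_if\|_p\lesssim\exp\big(C\sqrt i\log i-c\,i^{3/4}/p\big)\|f\|_p
  \qquad\text{for }1+1/\tau_i\le p<\infty .
\end{equation}

If $s>0$ and $1+1/s\le p<\infty$, then \eqref{eq:Mi} holds for every $i$ and
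its right-hand side is summable. By \eqref{eq:split},
$\|\MM f\|_p\le C_p\|f\|_p$.

For (ii), let $|f|\le1$ and apply \eqref{eq:Mi} with $p_i=1+1/\tau_i$, which
lies in $[2,2i^{1/8}]$. We get $\|\MM_if\|_{p_i}\le\epsilon_i^2\|f\|_{p_i}$,
where $\epsilon_i=C\exp(-ci^{5/8})$. When $\epsilon_i\le1$, Chebyshev's
inequality gives
\[
  |\{\MM_if>\epsilon_i\}|\le\epsilon_i^{p_i}\|f\|_{p_i}^{p_i}
  \le\epsilon_i\|f\|_1 .
\]
Given $\epsilon\in(0,1)$, choose $J$ with $\sum_{i>J}\epsilon_i<\epsilon/2$.
Then \eqref{eq:split} and the weak type $(1,1)$ bound for $f^*$ show that
$|\{\MM f>\epsilon\}|\le C_\epsilon\|f\|_1$.

By monotone convergence, both maximal inequalities extend to nonnegative
lower semicontinuous functions (bounded by $1$ in the case of (ii)). They
then extend to Borel functions $f$, since $|f|$ has a lower semicontinuous
majorant with almost the same norm, which can be truncated at $1$ when
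$|f|\le1$.

It remains to prove differentiation. This is a local statement, so we may
assume that $f$ has compact support. For continuous $f_0$ we have
\[
  \limsup_{t\to0}|T_tf-f|\le\MM(f-f_0)+|f-f_0| .
\]
In case (i), let $f_0\to f$ in $L^p$. In case (ii), normalize so that
$|f|\le1/2$, and let $f_0\to f$ in $L^1$ with $|f_0|\le1/2$. In both cases
the right-hand side tends to zero in measure, so the left-hand side vanishes
almost everywhere.
\end{proof}

\section{Concluding remarks}\label{sec:end}

Theorem \ref{thm:main} determines the dimensions in which a maximal
inequality on some $L^p$, $p<\infty$, is possible: they are exactly the
positive ones. The best range of $p$ remains open, and we believe that the
simple necessary condition gives the right answer.

\begin{conj}
For every $s\in(0,1)$ there is a probability measure, supported on a set of
dimension $s$, for which $\MM$ is bounded on $L^p(\R)$ for all $p>1/s$.
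\end{conj}

\begin{itemize}
\item Our proof bounds the norms of the individual projections $\pi_a\nu$,
and Remark \ref{rmk:sharp} shows that $1+1/s$ is the limit of such an
argument. The maximal operator sees only the average $\E\,\pi_a\nu$. A proof
of the conjecture would have to use the fact that the different projections
cannot all be large in the same place.
\item The bases $b_m$ tend to infinity so that the factors $(\log b_m)^3$ in
Theorem \ref{thm:digits} cost less than any power of the frequency. We
therefore obtain the correct size of $\mu$ on small intervals only up to
subpolynomial factors. It would be interesting to find Ahlfors regular
examples in every dimension $s\le1/2$, as \cite{SS} does for $s>1/2$.
\end{itemize}

\end{document}
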